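\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\RU}{U}
\DeclareMathOperator{\SL}{SL}
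\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tr}{tr}

\keywords{Morley rank, Lascar rank, compact K\"ahler manifolds, families of complex tori}
\subjclass[2020]{Primary: 03C45, 32J27. Secondary: 03C98, 14G35.}

\begin{document}
\title[Morley and Lascar ranks]{The Morley and Lascar ranks of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold, regarded as a first-order structure in the language of analytic sets. Pillay and Scanlon showed, by means of a non-K\"ahler example, that Morley rank and Lascar rank can differ in such a structure. We prove that they also differ for K\"ahler manifolds, and by any prescribed amount: for all integers $2\leq u\leq r$ there is a compact K\"ahler manifold whose generic type has Lascar rank $u$ and Morley rank $r$. We deduce this from the existence, for each $d\geq 2$, of a compact K\"ahler manifold fibred over a curve in complex tori without algebraic factor, such that all but countably many fibres are simple while the fibres over a dense set have exactly $d$ simple factors. It follows that in the theory of compact K\"ahler manifolds Morley rank is not definable and the dimensional order property holds. The tori are obtained by altering the complex structure on the unitary part of a local system over a Shimura curve, and their subtori are counted by Lie theory and Galois theory.
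\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}
In what follows, a \emph{variety} is a reduced irreducible compact complex space, a \emph{subvariety} is an irreducible closed analytic subset, and manifolds are connected. We write $\cA$ for the many-sorted structure which has a sort for each variety and a predicate for each closed analytic subset of a product of sorts. We write $\cC$ for the part of $\cA$ whose sorts are the holomorphic images of compact K\"ahler manifolds. The \emph{generic type} $p_X$ of a variety $X$ is the type of a point of $X$, in an elementary extension of $\cA$, which lies on no proper subvariety. Morley rank and Lascar rank are denoted by $\RM$ and $\RU$. The \emph{length} $\ell(A)$ of a complex torus $A$ is the largest $k$ for which there is a chain of subtori $0=A_0\subsetneq\cdots\subsetneq A_k=A$, and $A$ is \emph{simple} if $\ell(A)=1$. We say that $A$ is \emph{without algebraic factor} if no non-zero quotient of a subtorus of $A$ is an abelian variety.

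Zilber \cite{Zil93} proved that every sort of $\cA$ has finite Morley rank. A variety $X$ therefore carries three notions of dimension, which satisfy
$$\RU(p_X)\leq \RM(p_X)\leq \dim X.$$
The three agree when $X$ is projective. For a complex torus the first two agree, as they do for any group of finite Morley rank, although they may be smaller than the third. Whether Morley rank and Lascar rank coincide is one of the basic questions about a totally transcendental theory. For differentially closed fields it was answered in the negative by Hrushovski and Scanlon \cite{HS99}. For $\cA$ it was answered in the negative by Pillay and Scanlon \cite{PS02}, who used a family of complex tori due to Lieberman.

Lieberman's manifold is not K\"ahler, and the model theory of K\"ahler manifolds is known to be tamer than that of general compact complex manifolds. For instance, each of them is saturated in a suitable countable language \cite{Moo05b}; see \cite{Moo05a,MP08} for surveys. Moreover, Campana \cite{Cam06} proved that a fibration of a compact K\"ahler manifold is isotrivial if one of its smooth fibres is a sufficiently general torus or a non-projective irreducible hyperk\"ahler manifold, which rules out the obvious analogues of Lieberman's example. As far as we know, the following has remained open.

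\begin{question}\label{main question}
Do Morley rank and Lascar rank coincide in $\cC$? If they do not, which pairs $(\RU(p_X),\RM(p_X))$ arise from compact K\"ahler manifolds $X$?
\end{question}

\begin{remark}
The question has a geometric meaning. For a K\"ahler manifold $X$, the rank $\RU(p_X)$ only takes into account subvarieties which move in families covering $X$. The rank $\RM(p_X)$ also takes into account countable collections of subvarieties whose union is Zariski dense. So we are asking whether such a collection can be more complicated than every covering family.
\end{remark}

\emph{We show that the first part of Question~\ref{main question} has a negative answer, and we settle the second part for all Lascar ranks other than $1$.}

\begin{theorem}\label{main result}
Let $u$ and $r$ be integers with $2\leq u\leq r$. Then there is a compact K\"ahler manifold $X$ such that
$$\RU(p_X)=u\quad\text{and}\quad \RM(p_X)=\RM(X)=r.$$
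\end{theorem}

In particular, the Morley rank of a type in $\cC$ admits no bound in terms of its Lascar rank. Our smallest example with $u<r$ has dimension $9$ and $(u,r)=(2,3)$. The idea of separating the two ranks by means of a family in which the rank of the fibre jumps infinitely often comes from \cite{HS99} and \cite{PS02}. The difficulty lies in finding such a family with K\"ahler total space.

\begin{example}\label{ex:algebraic}
Consider the universal family of abelian surfaces with quaternionic multiplication over a compact Shimura curve. The total space is K\"ahler, and the length of the fibre jumps from $1$ to $2$ at every CM point. However, the fibres are projective, so each of them has Morley rank $2$. In order for the jump to be visible to Morley rank, the fibres have to be non-algebraic.
\end{example}

Theorem~\ref{main result} rests on the following statement, in which no model theory appears.

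\begin{theorem}\label{main result tori}
Let $d\geq 2$. There exist a compact K\"ahler manifold $X$, a smooth projective curve $Y$, and a surjective holomorphic submersion $X\to Y$ whose fibres $X_y$ are complex tori of dimension $d2^d$, with the following properties:
\begin{itemize}
\item[(a)] for every $y\in Y$, the torus $X_y$ is without algebraic factor and $\ell(X_y)\leq d$;
\item[(b)] for all but countably many $y\in Y$, the torus $X_y$ is simple;
\item[(c)] the set of $y\in Y$ with $\ell(X_y)=d$ is dense in $Y$.
\end{itemize}
\end{theorem}

The local system underlying our family is a sum of tensor products of Galois conjugates of a two-dimensional representation. Local systems of this kind were used by Mumford \cite{Mum69} and, in general, by Addington \cite{Add87} to construct families of abelian varieties. One summand of ours has unitary monodromy, and on this summand we use a constant complex structure which is compatible with no rational polarization. This is opposite to the procedure of Claudon, H\"oring and Lin \cite{CHL19}, who deform K\"ahler families of tori to families of abelian varieties. The point is that our change removes every algebraic factor but preserves the splitting of certain CM fibres. The tensor products are needed to obtain more than two factors.

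A family as in Theorem~\ref{main result tori} cannot be isotrivial. Hence it also gives a negative answer to \cite[Question~1.3]{Cam06} and to the nonmultidimensionality conjecture discussed in \cite{MP08}; see Proposition~\ref{prop:DOP}.

Section~\ref{sec:ranks} collects the facts about ranks that we need and computes the ranks of tori without algebraic factor. Section~\ref{sec:tori} contains the construction and the proof of Theorem~\ref{main result tori}. In Section~\ref{sec:proof} we derive Theorem~\ref{main result}, together with some other consequences for $\Th(\cC)$.

We end the introduction with the case that Theorem~\ref{main result} leaves out. A compact K\"ahler manifold $X$ of positive dimension has $\RU(p_X)=1$ exactly when it is simple, that is, not covered by proper subvarieties of positive dimension \cite[Section~5]{MP08}. Such an $X$ has $\RM(p_X)>1$ exactly when the union of these subvarieties is Zariski dense. Our examples are fibred over a curve, and we do not decide whether this can happen.

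\section{Some rank computations involving complex tori}\label{sec:ranks}
\subsection{Some known results}
We use \cite{Pil96} as a reference for stability theory. For the next theorem, see \cite{Zil93}, \cite[Fact~2.9]{PS03} and \cite{Moo05a}.

\begin{theorem}[Zilber]\label{thm:Zilber}
The definable sets of $\cA$ are the Boolean combinations of closed analytic sets, and each of them has finite Morley rank. Moreover $\cA$ is $\aleph_1$-compact: a countable family of definable sets with the finite intersection property has non-empty intersection.
\end{theorem}

By the last assertion, each reduct of $\cA$ to a countable language is $\aleph_1$-saturated, so Morley rank can be computed in $\cA$ itself. In other words, a definable set has Morley rank at least $k+1$ if and only if it has infinitely many pairwise disjoint subsets of Morley rank at least $k$ which are definable in $\cA$.

We also use the inequality $\RU(p)\leq\RM(p)$ and Lascar's equality
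\begin{equation}\label{eq:Lascar}
\RU(a,b)=\RU(a/b)+\RU(b),
\end{equation}
which holds because all ranks are finite. It implies that $\RU(p_{Z\times Z'})=\RU(p_Z)+\RU(p_{Z'})$ for varieties $Z$ and $Z'$. It also implies that $\RU(p_Z)>\RU(p_{Z'})$ if there is a dominant meromorphic map $Z\dashrightarrow Z'$ and $\dim Z>\dim Z'$.

For the following theorem, see \cite[\S10]{Uen75}.

\begin{theorem}[Ueno]\label{thm:Ueno}
Let $Z$ be a subvariety of a complex torus $A$ with $0\in Z$, and let $B$ be the identity component of the stabilizer of $Z$. Then $Z/B$ is contained in a subtorus of $A/B$ which is an abelian variety.
\end{theorem}

\subsection{Some consequences}

\begin{lemma}\label{lem:RM bounds}
Let $Z$ be a variety and let $k\geq 0$.
\begin{itemize}
\item[(a)] If every proper subvariety of $Z$ has Morley rank at most $k$, then $\RM(Z)\leq k+1$. In particular, $\RM(Z)\leq \dim Z$.
\item[(b)] If $Z$ contains infinitely many pairwise disjoint subvarieties $Z_n$ of codimension $1$ with $\RM(p_{Z_n})\geq k$, then $\RM(p_Z)\geq k+1$.
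\end{itemize}
\end{lemma}
\begin{proof}
Of two disjoint definable subsets of $Z$, at least one lies in a finite union of proper subvarieties. This gives the first assertion of (a), and the second follows by induction. For (b), a definable set belonging to $p_Z$ contains a dense Zariski open subset $O$ of $Z$. The complement of $O$ contains only finitely many $Z_n$. For all other $n$ we have $O\cap Z_n\in p_{Z_n}$, hence $\RM(O\cap Z_n)\geq k$.
\end{proof}

\begin{proposition}\label{prop:tori}
Let $A$ be a complex torus without algebraic factor and let $s\geq 0$. Every subvariety $Z$ of $A\times\bP^s$ has the form $(a+B)\times Q$, where $a\in A$, $B$ is a subtorus of $A$, and $Q$ is a subvariety of $\bP^s$. Moreover,
$$\RU(p_Z)=\RM(p_Z)=\RM(Z)=\ell(B)+\dim Q.$$
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:Ueno}, every subvariety of $A$ is a translate of a subtorus. Let $a+B$ be the image of $Z$ in $A$. Since $B$ has no quotient of dimension $1$, it contains no divisor, and so it has no non-constant meromorphic function. Over a dense Zariski open set, the fibres of $Z\to a+B$ are cycles in $\bP^s$ of fixed dimension and degree, and the ratios of their Chow coordinates are meromorphic functions on $a+B$. Hence these fibres are all equal, and $Z=(a+B)\times Q$.

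Put $k=\ell(B)+\dim Q$. This number decreases strictly when we pass to a proper subvariety of $Z$, so Lemma~\ref{lem:RM bounds}(a) and induction give $\RM(Z)\leq k$. On the other hand, taking successive quotients of $B$ and linear projections of $Q$, we obtain a chain of $k$ dominant meromorphic maps starting from $Z$, each of which lowers the dimension. Hence $\RU(p_Z)\geq k$. Since $\RU(p_Z)\leq\RM(p_Z)\leq\RM(Z)$, we are done.
\end{proof}

\section{Proof of Theorem~\ref{main result tori}}\label{sec:tori}
We fix $d\geq 2$. For a $\Q$-vector space $N$, we write $N_\R=N\otimes_\Q\R$.

\subsection{The lattice}\label{subsec:lattice}
Let $F$ be a totally real number field of degree $d$ whose Galois closure $L\subset\R$ has Galois group $S_d$. Let $E=F(i)$, and let $\sigma_1,\ldots,\sigma_d\colon E\to\C$ be the embeddings which fix $i$. Put $K=L(i)$ and $\cG=\Gal(K/\Q(i))$. We identify $\cG$ with $S_d$ by the rule $g\circ\sigma_j=\sigma_{g(j)}$.

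Choose $\theta\in F$ with $\sigma_1(\theta)<0$ and $\sigma_j(\theta)>0$ for $j\geq 2$. Let $h$ be the Hermitian form $\bar z_1w_1+\theta\bar z_2w_2$ on $E^2$, and let $h_j$ be the form on $\C^2$ obtained by applying $\sigma_j$. Let $G\subset\SL_2(E)$ and $G_j\subset \SL_2(\C)$ be the special unitary groups of $h$ and $h_j$. Thus $G_1\cong\SU(1,1)$, and $G_j\cong\SU(2)$ for $j\geq 2$. Let $\fg\subset M_2(E)$ be the set of matrices of trace zero which are skew-adjoint for $h$, and let $\fs=\fsl_2(E)$. We regard $\fg$ and $\fs$ as Lie algebras over $\Q$, of dimensions $3d$ and $6d$; note that $\fs$ is simple. The embeddings $\sigma_j$ give
$$\fg_\R=\fg_1\oplus\cdots\oplus\fg_d,\qquad \fs_\R=\fs_1\oplus\cdots\oplus\fs_d,$$
where $\fg_j$ is the Lie algebra of $G_j$ and $\fs_j=\fsl_2(\C)$.

For $1\leq j\leq d$, put
$$T_j=\bigotimes_{l\neq j}\C^2,\qquad W_j=T_j\otimes\C^2,\qquad W=W_1\oplus\cdots\oplus W_d,$$
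the tensor products being over $\C$. We call the factor of $T_j$ with index $l$ its \emph{$l$-th slot}. The standard basis of $W$ is indexed by the set $\cP$ of triples $(j,S,\nu)$ with $S\subseteq\{1,\ldots,d\}\setminus\{j\}$ and $\nu\in\{1,2\}$. Here $e_{j,S,\nu}\in W_j$ has the second basis vector of $\C^2$ in the slots belonging to $S$, the first basis vector in the other slots, and the $\nu$-th basis vector in the last factor. The group $\cG$ acts on $\cP$ by $g(j,S,\nu)=(g(j),g(S),\nu)$. Define
$$V=\Bigl\{\sum_{p\in\cP}c_pe_p\colon\ c_p\in K\text{ and }c_{g(p)}=g(c_p)\text{ for all $g\in\cG$, $p\in\cP$}\Bigr\},$$
and let $\Lambda\subset V$ be the subgroup on which all $c_p$ lie in the ring of integers $\cO_K$. Galois descent gives $V\otimes_{\Q(i)}K=K^{\cP}$. Hence $V_\R=V\otimes_{\Q(i)}\C=W$, and $\Lambda$ is a lattice in the real vector space $W$, which has dimension $d2^{d+1}$.

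We let $G$, $\fg$ and the ring $M_2(E)$ act on each $W_j$ as follows:
\begin{itemize}
\item $\gamma\in G$ acts on $T_j$ by $\bigotimes_{l\neq j}\sigma_l(\gamma)$;
\item $a\in\fg$ acts on $T_j$ by the sum over $l\neq j$ of $\sigma_l(a)$ acting in the $l$-th slot;
\item $m\in M_2(E)$ acts by $\sigma_j(m)$ on the last factor $\C^2$.
\end{itemize}
The matrix $(t_{p,q})$ of each of these operators has entries in $K$ and satisfies $t_{g(p),g(q)}=g(t_{p,q})$. Therefore all of them preserve $V$, and $G\cap\SL_2(\cO_E)$ preserves $\Lambda$. The action of $M_2(E)$ commutes with the other two, so we get a representation $\rho$ of $\fg\oplus\fs$ on $V$. After extending scalars to $\R$, the algebra $\fg_l$ acts in the $l$-th slot of $W_j$ for $j\neq l$ and kills $W_l$. The algebra $\fs_l$ acts on the last factor of $W_l$ and kills $W_j$ for $j\neq l$.

\subsection{The family of tori}

\begin{lemma}\label{lem:xi}
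There exists $\xi\in\fs_1$ with $\xi^2=-1$ such that $\xi\notin N_\R$ for every proper $\Q$-subspace $N$ of $\fs$.
\end{lemma}
\begin{proof}
The elements of $\fsl_2(\C)$ with square $-1$ form the smooth connected quadric $\Xi=\{\det=1\}$. A non-zero $\Q$-linear form on $\fs$ can be written as $z\mapsto\operatorname{Tr}_{E/\Q}\tr(bz)$ with $0\neq b\in\fs$. Its $\R$-linear extension restricts to $2\operatorname{Re}\varphi$ on $\fs_1$, where $\varphi(z)=\tr(\sigma_1(b)z)$ is a non-zero $\C$-linear form. If $\operatorname{Re}\varphi$ vanished on $\Xi$, then the holomorphic function $\varphi$ would be constant on $\Xi$. This is impossible because $\Xi$ lies in no affine hyperplane. So each of these countably many forms vanishes on a nowhere dense closed subset of $\Xi$, and Baire's theorem provides $\xi$.
\end{proof}

We fix such a $\xi$. Let $x_0=\operatorname{diag}(i,-i)\in\fg_1$, and let $D\subset\fg_1$ be its conjugacy class under $G_1$. For $x\in D$, let $L^{\pm}_x\subset\C^2$ be the eigenline of $x$ with eigenvalue $\pm i$. These lines are orthogonal for $h_1$, which is positive on $L_x^+$ and negative on $L_x^-$. The map $x\mapsto L^-_x$ identifies $D$ with the disc of $h_1$-negative lines in $\bP^1$, and we give $D$ the resulting complex structure. Define
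$$J_x=\rho(x+\xi)\qquad (x\in D).$$
On $W_1$ this operator is $\xi$ acting on the last factor, and on $W_j$ for $j\geq 2$ it is $x$ acting in the first slot. Hence $J_x^2=-1$. Let $A_x$ be the torus $W/\Lambda$ with complex structure $J_x$; it has dimension $d2^d$. The group $G$ acts on $D$ through $\sigma_1$, and
\begin{equation}\label{eq:equivariance}
\gamma J_x\gamma^{-1}=J_{\gamma\cdot x}\qquad\text{for $\gamma\in G$ and $x\in D$.}
\end{equation}

Let $\Gamma$ be a torsion-free subgroup of finite index in $G\cap\SL_2(\cO_E)$. The form $h$ is anisotropic because $h_2$ is definite, and $G_2,\ldots,G_d$ are compact. By the theorem of Borel and Harish-Chandra \cite{BHC62}, $\sigma_1(\Gamma)$ is then a discrete cocompact subgroup of $G_1$. So $\Gamma$ acts freely on $D$, and $Y:=\Gamma\backslash D$ is a smooth projective curve. Put
$$X=(\Lambda\rtimes\Gamma)\backslash(D\times W).$$

\begin{proposition}\label{prop:Kahler}
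The space $X$ is a compact K\"ahler manifold, and $X\to Y$ is a holomorphic submersion whose fibre over the image of $x\in D$ is $A_x$.
\end{proposition}
\begin{proof}
Let $\Phi_x$ be the $(-i)$-eigenspace of $J_x$ in $W\otimes_\R\C=W\oplus\overline{W}$. Its part in $W_1\oplus\overline{W}_1$ does not depend on $x$. For $j\geq 2$, write $W_j=\C^2\otimes W_j'$ by separating the first slot. The part of $\Phi_x$ in $W_j\oplus\overline{W}_j$ is
$$(L^-_x\otimes W'_j)\oplus\overline{L^+_x\otimes W_j'}.$$
The line $L_x^+$ is the $h_1$-orthogonal of $L_x^-$, so it varies antiholomorphically. Thus $\Phi_x$ varies holomorphically, and $D\times W$ is identified with the holomorphic vector bundle on $D$ with fibres $(W\otimes_\R\C)/\Phi_x$. The constant sections $D\times\{w\}$ are holomorphic. Hence the complex structure on the tangent space at $(x,w)$ is the direct sum of that of $D$ and of $J_x$. By \eqref{eq:equivariance}, the group $\Lambda\rtimes\Gamma$ acts holomorphically. The action is free, properly discontinuous and cocompact, so it only remains to find a K\"ahler form.

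Let $h'$ be a Hermitian form on $\C^2$ for which the two eigenlines of $\xi$ are orthogonal, the $i$-eigenline is positive, and the $(-i)$-eigenline is negative. Let $h''$ be the standard positive definite form on $\C^2$. Consider the $G$-invariant Hermitian form $H=H_1\oplus\cdots\oplus H_d$ on $W$, where
$$H_1=\Bigl(\bigotimes_{l\neq 1}h_l\Bigr)\otimes h'\qquad\text{and}\qquad H_j=\Bigl(\bigotimes_{l\neq j}h_l\Bigr)\otimes h''\quad\text{for $j\geq 2$.}$$
For each $x\in D$ we have an $H$-orthogonal decomposition $W=W^+\oplus W^-$ such that $J_x=\pm i$ on $W^{\pm}$ and $\pm H$ is positive definite on $W^\pm$. So the real alternating form $\omega=\operatorname{Im}H$ is $J_x$-invariant, and for $0\neq w=w^++w^-$ we get
$$\omega(w,J_xw)=H(w^+,w^+)-H(w^-,w^-)>0.$$
Regard $\omega$ as a constant $2$-form on $W$, and let $\omega_D$ be the Poincar\'e form of $D$. By our description of the complex structure, $\omega_D+\omega$ is a closed positive $(1,1)$-form on $D\times W$. It is invariant under $\Lambda\rtimes\Gamma$, so it descends to $X$.
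\end{proof}

\subsection{Some reductions}
Fix $x\in D$. The subtori of $A_x$ correspond to the $\Q$-subspaces $N\subseteq V$ such that $N_\R$ is stable under $J_x$. To study them we use the Lie algebra version of the Mumford--Tate group. Let $\fm$ be the smallest Lie subalgebra of $\fg\oplus\fs$ with $x+\xi\in\fm_\R$. The stabilizer of $N$ in $\fg\oplus\fs$ is a subalgebra whose formation commutes with extension of scalars. Therefore $N_\R$ is stable under $J_x$ if and only if $N$ is stable under $\fm$.

\begin{lemma}\label{lem:Goursat}
We have $\fm=\ft\oplus\fs$, where $\ft$ is a subalgebra of $\fg$. Moreover, $\ft$ contains a non-zero $F$-subspace $\fa$ of $\fg$ such that $x\in\fa_\R$.
\end{lemma}
\begin{proof}
By the choice of $\xi$, the projection $\fm\to\fs$ is surjective. Hence $\fm\cap\fs$ is an ideal of $\fs$. It is non-zero because $\dim\fm\geq 6d>\dim\fg$. Since $\fs$ is simple, we get $\fs\subseteq\fm$, and so $\fm=\ft\oplus\fs$ with $x\in\ft_\R$.

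Let $\fa\subseteq\ft$ be the smallest $\Q$-subspace of $\fg$ with $x\in\fa_\R$. For $c\in F^*$ we have $cx=\sigma_1(c)x$, because $x\in\fg_1$. So $x\in(c\fa)_\R$, and the minimality of $\fa$ gives $c\fa=\fa$.
\end{proof}

As a $\Q$-algebra, $M_2(E)$ is generated by $\fs$. Thus the subtori of $A_x$ correspond to the $M_2(E)$-submodules of $V$ which are stable under $\ft$. Let $M\subset V$ be the image of the idempotent $\operatorname{diag}(1,0)\in M_2(E)$. It is an $E$-vector space on which $\fg$ acts $E$-linearly. We have $V=M\otimes_EE^2$ and $M_\R=T_1\oplus\cdots\oplus T_d$, whence
\begin{equation}\label{eq:M}
M\otimes_{E,\sigma_1}\C=T_1.
\end{equation}
We conclude that \emph{the subtori of $A_x$ are in inclusion-preserving bijection with the $\ft$-stable $E$-subspaces of $M$.}

\subsection{The subtori of the fibres}
In view of Proposition~\ref{prop:Kahler}, the next three propositions prove Theorem~\ref{main result tori}.

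\begin{proposition}\label{prop:no algebraic factor}
For every $x\in D$, the torus $A_x$ is without algebraic factor.
\end{proposition}
\begin{proof}
Suppose otherwise. Then there are $\fm$-stable subspaces $N\subsetneq N'$ of $V$ and an alternating $\Q$-bilinear form $\psi$ on $N'/N$ such that, on $(N'/N)_\R$,
$$\psi(J_xv,w)+\psi(v,J_xw)=0,\qquad \psi(v,J_xv)>0\ \text{ for $v\neq 0$}.$$
The elements of $\fm$ which are skew-adjoint for $\psi$ form a subalgebra, and by minimality this subalgebra is $\fm$. By Lemma~\ref{lem:Goursat}, $\psi$ is then invariant under the connected group $\SL_2(\C)$ with Lie algebra $\fs_1$.

Since $N'/N$ is a non-zero $E$-vector space, the summand $(N'/N)\otimes_{E,\sigma_1}\C$ of $(N'/N)_\R$ contains a vector $v\neq 0$. This summand is a subquotient of $W_1$, so $J_x$ acts on it as $\xi$. Choose $g\in\SL_2(\C)$ which interchanges the eigenlines of $\xi$, so that $g^{-1}\xi g=-\xi$. Then
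$$0<\psi(gv,\xi gv)=\psi(v,g^{-1}\xi gv)=-\psi(v,\xi v)<0,$$
which is absurd.
\end{proof}

\begin{proposition}\label{prop:length}
We have $\ell(A_x)\leq d$ for every $x\in D$, and $\ell(A_x)=1$ for all but countably many $x\in D$.
\end{proposition}
\begin{proof}
Let $\fa$ be as in Lemma~\ref{lem:Goursat}, and take $0\neq a\in\fa$. For $l\geq 2$, the matrix $\sigma_l(a)$ is a non-zero element of $\fg_l\cong\mathfrak{su}(2)$. So it has non-zero eigenvalues $\pm\lambda_l$, where $\lambda_l^2=-\sigma_l(\det a)$. Since $F$ is dense in $F_\R=\R^d$, after multiplying $a$ by an element of $F^*$ we may assume that the $2^{d-1}$ numbers
$$\lambda(\epsilon)=\epsilon_2\lambda_2+\cdots+\epsilon_d\lambda_d,\qquad \epsilon\in\{\pm1\}^{d-1},$$
are distinct. They are the eigenvalues of $a$ on $T_1$. By \eqref{eq:M}, they are the roots of $\sigma_1(\chi)$, where $\chi$ is the characteristic polynomial of $a$ on the $E$-vector space $M$. The length of a chain of $a$-stable subspaces of $M$ is at most the number of irreducible factors of $\chi$ over $E$. Hence $\ell(A_x)$ is at most the number of orbits of $\Delta:=\Gal(\overline{\Q}/\sigma_1(E))$ on the numbers $\lambda(\epsilon)$.

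An element $\tau\in\Delta$ restricts to an element $g\in\cG$ with $g(1)=1$, and every such $g$ arises in this way. Moreover $\tau(\lambda_l)=\pm\lambda_{g(l)}$. So $\Delta$ acts on the vectors $\epsilon$ by permutations of the coordinates combined with changes of sign, and every permutation occurs. The number of orbits is the dimension of the space of $\Delta$-invariant functions on $\{\pm1\}^{d-1}$. The monomials $\prod_{l\in S}\epsilon_l$, for $S\subseteq\{2,\ldots,d\}$, form a basis of all functions, and up to sign $\Delta$ permutes the monomials of each degree transitively. An invariant function is therefore determined by one coefficient in each of the degrees $0,\ldots,d-1$. This shows that $\ell(A_x)\leq d$.

If $\dim_F\fa=1$, then $x$ is a real multiple of $\sigma_1(a)$. Since $\fg$ is countable and $x^2=-1$, this happens for only countably many $x$. Suppose that $\dim_F\fa\geq 2$. For each $l\geq 2$, the algebra $\ft_\R$ then contains a plane in $\fg_l\cong\mathfrak{su}(2)$, and hence all of $\fg_l$. The complex representation $T_1$ of $\fg_2\oplus\cdots\oplus\fg_d$ is irreducible. By \eqref{eq:M}, the only $\ft$-stable $E$-subspaces of $M$ are $0$ and $M$, so $A_x$ is simple.
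\end{proof}

\begin{proposition}\label{prop:dense}
The orbit $G\cdot x_0$ is dense in $D$, and $\ell(A_x)=d$ for every $x$ in this orbit.
\end{proposition}
\begin{proof}
For $0\leq k\leq d-1$, let $W^{(k)}\neq 0$ be the complex span of the vectors $e_{j,S,\nu}$ with $|S|=k$. The corresponding subset of $\cP$ is stable under $\cG$, so Galois descent gives $W^{(k)}=(V\cap W^{(k)})_\R$. Since $x_0$ is diagonal and $\xi$ only acts on the index $\nu$, each $W^{(k)}$ is stable under $J_{x_0}$. As $W$ is the direct sum of these $d$ subspaces, $\ell(A_{x_0})\geq d$, and equality holds by Proposition~\ref{prop:length}. Every $\gamma\in G$ preserves $V$, so by \eqref{eq:equivariance} the torus $A_{\gamma\cdot x_0}$ is isogenous to $A_{x_0}$ and has the same length.

For $a\in\fg$ we have $\det(1\pm a)=1+\det a\neq 0$, since $\sigma_2(\det a)\geq 0$. Thus the Cayley transform $(1+a)(1-a)^{-1}$ lies in $G$. Because $\sigma_1(\fg)$ is dense in $\fg_1$, the closure of $\sigma_1(G)$ contains a neighbourhood of the identity in the connected group $G_1$. So $\sigma_1(G)$ is dense in $G_1$, and $G\cdot x_0$ is dense in $D$.
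\end{proof}

\section{Proof of Theorem~\ref{main result} and further remarks}\label{sec:proof}
In this section $X\to Y$ is a family as in Theorem~\ref{main result tori}, for some $d\geq 2$.

\subsection{A reduction}
If $u=r$, then $\bP^u$ satisfies the conclusion of Theorem~\ref{main result}. If $u<r$, we take $d=r-u+1$ and $s=u-2$ in the following statement.

\begin{theorem}\label{thm:ranks of product}
For every $s\geq 0$, we have
$$\RU(p_{X\times\bP^s})=s+2\quad\text{and}\quad\RM(p_{X\times\bP^s})=\RM(X\times\bP^s)=s+d+1.$$
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:ranks of product}}
We first deal with Lascar rank.

\begin{lemma}\label{lem:strongly minimal}
Let $\eta$ realize $p_Y$ in a saturated elementary extension of $\cA$. Then the fibre $X_\eta$ is strongly minimal.
\end{lemma}
\begin{proof}
The fibre is infinite. Suppose that a formula $\phi(z,b)$ defines an infinite and co-infinite subset of $X_\eta$. Consider the following countably many conditions on a pair $(y,c)$. The point $y\in Y$ differs from each point whose fibre is not simple; and, for every $n$, both $\phi(z,c)$ and its negation have at least $n$ solutions in $X_y$. They are all satisfied by $(\eta,b)$, so they are finitely satisfiable in $\cA$. By Theorem~\ref{thm:Zilber} they have a common solution $(y,c)$ in $\cA$. But then $X_y$ is simple, so its only proper subvarieties are points by Proposition~\ref{prop:tori}. Hence its definable subsets are finite or cofinite, a contradiction.
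\end{proof}

Let $z$ realize $p_X$ and let $\eta$ be its image in $Y$. Then $z$ is not algebraic over $\eta$, so $\RU(z/\eta)=1$ by Lemma~\ref{lem:strongly minimal}. Now \eqref{eq:Lascar} gives $\RU(p_X)=2$ and $\RU(p_{X\times\bP^s})=s+2$.

Next, there are infinitely many $y\in Y$ with $\ell(X_y)=d$. The corresponding divisors $X_y\times\bP^s$ are pairwise disjoint, and their generic types have Morley rank $s+d$ by Proposition~\ref{prop:tori}. Lemma~\ref{lem:RM bounds}(b) yields $\RM(p_{X\times\bP^s})\geq s+d+1$. The proof is completed by the case $Q=Y\times\bP^s$ of the next lemma.

\begin{lemma}\label{lem:upper bound}
Let $Q$ be a subvariety of $Y\times\bP^s$ which surjects onto $Y$, and let $X_Q=X\times_YQ$. Then every proper subvariety of $X_Q$ has Morley rank at most $d+\dim Q-1$, and $\RM(X_Q)\leq d+\dim Q$.
\end{lemma}
\begin{proof}
The space $X_Q$ is a variety, since it is smooth over $Q$ with connected fibres. So the second assertion follows from the first by Lemma~\ref{lem:RM bounds}(a). We use induction on $\dim Q$. Let $Z$ be a proper subvariety of $X_Q$, and let $Z_0$ be its image in $X$.

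If $Z$ lies over a point $y\in Y$, then $Z\subseteq X_y\times Q_y$, where $\dim Q_y=\dim Q-1$. Since $\ell(X_y)\leq d$, Proposition~\ref{prop:tori} gives the required bound.

Assume now that $Z$ surjects onto $Y$. Then all fibres of $Z\to Y$ and of $Z_0\to Y$ have pure codimension $1$. Looking at a point $y$ for which $X_y$ is simple, we see that either $Z_0$ is a curve or $Z_0=X$. In the first case $Z\to Q$ has finite fibres, so
$$\RM(Z)\leq\dim Z\leq\dim Q\leq d+\dim Q-1.$$

In the second case, let $Q'$ be the set of points of $Q$ over which $Z$ contains the whole fibre of $X_Q\to Q$. It is a closed analytic set, by the semicontinuity of fibre dimension, and $Q'\neq Q$. Whenever $X_y$ is simple, some irreducible component of $Z_y$ surjects onto $X_y$. By Proposition~\ref{prop:tori}, this component is the product of $X_y$ with a subvariety of $\bP^s$, so it lies in $X\times_YQ'$. Thus the closed analytic subset $X\times_YQ'$ of $Z$ contains infinitely many divisors of $Z$, and it must equal $Z$. In particular $Q'$, being the image of $Z$, is a proper subvariety of $Q$ which surjects onto $Y$. This is impossible if $\dim Q=1$. Otherwise, the induction hypothesis gives $\RM(Z)\leq d+\dim Q'\leq d+\dim Q-1$.
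\end{proof}

\subsection{Further remarks}
Theorem~\ref{main result} compares the two ranks of a single type. The Morley rank of a K\"ahler manifold can in fact exceed the Lascar ranks of all of its types, by as much as one likes.

\begin{proposition}\label{prop:all types}
The following hold:
\begin{itemize}
\item[(a)] For every $m\geq 1$, there is a compact K\"ahler manifold of Morley rank at least $3m$ in which every type has Lascar rank at most $2m$.
\item[(b)] Morley rank is not definable in $\cC$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $d=2$. A complete type in $X$ over the empty set is the generic type of a subvariety $Z$. If $Z=X$, its Lascar rank is $2$. If $Z\neq X$, then $\RU(p_Z)\leq\RM(Z)\leq 2$ by Lemma~\ref{lem:upper bound} with $s=0$. By \eqref{eq:Lascar}, every type in $X^m$ has Lascar rank at most $2m$. On the other hand, Morley rank is superadditive on products, so $\RM(X^m)\geq m\RM(X)=3m$. This proves (a).

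By Proposition~\ref{prop:tori} we have $\RM(X_y)=\ell(X_y)$. Hence the set of $y\in Y$ with $\RM(X_y)=2$ is countably infinite. Definable subsets of $Y$ are finite or cofinite, and (b) follows.
\end{proof}

Recall that a superstable theory is \emph{multidimensional} if some non-algebraic stationary type is orthogonal to the empty set. It has the \emph{dimensional order property} if there are $a$-models $M_1$ and $M_2$, independent over a common $a$-submodel $M_0$, and a non-algebraic type over the $a$-prime model over $M_1\cup M_2$ which is orthogonal to both $M_1$ and $M_2$. Pillay and Scanlon \cite{PS02} proved that $\Th(\cA)$ has this property.

\begin{proposition}\label{prop:DOP}
The theory $\Th(\cC)$ is multidimensional and has the dimensional order property.
\end{proposition}
\begin{proof}
For $\eta$ realizing $p_Y$, let $q_\eta$ be the generic type of the strongly minimal set $X_\eta$. We use two standard facts \cite[Chapter~1, Section~4]{Pil96}. First, $q_\eta$ is orthogonal to the empty set if it is orthogonal to $q_{\eta'}$ for a realization $\eta'$ of $p_Y$ independent from $\eta$. Second, in that case $q_\eta$ is orthogonal to every set which is independent from $\eta$.

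Suppose that $q_\eta$ and $q_{\eta'}$ are not orthogonal. Then some formula $\phi(z,z',b)$ defines a subset of $X_\eta\times X_{\eta'}$ whose two projections are surjective and have fibres of size at most $n$, for some $n$. The set of pairs $(y,y')\in Y^2$ for which some instance of $\phi$ has this property on $X_y\times X_{y'}$ is definable without parameters and contains $(\eta,\eta')$. So it contains a dense Zariski open subset of $Y^2$. By Theorem~\ref{main result tori}, it contains a pair with $\ell(X_y)=1$ and $\ell(X_{y'})=d$. Definable surjections with finite fibres preserve Morley rank, so $1=\RM(X_y)=\RM(X_{y'})=d$, a contradiction. Hence $q_\eta$ is orthogonal to the empty set.

Now fix a non-constant holomorphic map $f\colon Y\to\bP^1$ and an $a$-model $M_0$. Choose $a$-models $M_1$ and $M_2$ which contain $M_0$, are independent over it, and contain elements $t_1\in M_1\setminus M_0$ and $t_2\in M_2\setminus M_0$ of the affine line. Let $\eta$ satisfy $f(\eta)=t_1+t_2$. Then $\eta$ is algebraic over $M_1\cup M_2$, and it is generic in $Y$ over each of $M_1$ and $M_2$. The non-forking extension of $q_\eta$ to the $a$-prime model over $M_1\cup M_2$ is therefore orthogonal to $M_1$ and to $M_2$.
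\end{proof}

\end{document}
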